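\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\sB}{\mathsf B}
\newcommand{\sH}{\mathsf H}
\newcommand{\sI}{\mathsf I}
\newcommand{\sM}{\mathsf M}
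\newcommand{\sN}{\mathsf N}
\newcommand{\sP}{\mathsf P}
\newcommand{\ba}{\mathbf a}
\newcommand{\uz}{\mathrm u_\zeta}
\newcommand{\Uz}{\mathrm U_\zeta}
\newcommand{\Wex}{W_{\mathrm{ex}}}
\newcommand{\ton}{\theta_{\mathrm{on}}}
\newcommand{\tout}{\theta_{\mathrm{out}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\id}{id}

\title[Center of the small quantum group]{The center of the small quantum group and the affine Springer fiber conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bezrukavnikov, Boixeda Alvarez, Shan and Vasserot conjectured that the center of the category of graded modules over the small quantum group is the cohomology of an affine Spaltenstein fiber. We prove this in type $A$ and disprove it in every other type. In type $A$ we also show that the group acts trivially on the center of the small quantum group, and we obtain the dimension formulas predicted by Lachowska, Qi and Frenkel. In all types we compute the dimension of the invariant part of the center, block by block.
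\end{abstract}

\maketitle

\section{Introduction}

\subsection{The main results}
This paper decides, for each root system, whether the geometric model for the center of the small quantum group proposed in \cite{BBSV} is correct.

Let $G$ be a simply connected quasi-simple complex group, with maximal torus $T$, weight lattice $\Lambda$, root lattice $Q$, Weyl group $W$, rank $r$ and Coxeter number $h$. Let $\zeta$ be a root of unity of odd order $\ell>h$, with $\ell$ prime to $|\Lambda/Q|$, and prime to $3$ in type $G_2$. Let $\uz\subset\Uz$ be the small quantum group and Lusztig's quantum group. The group $G$ acts on the center $Z(\uz)$. Let $\cC$ be the category of finite dimensional $\Lambda$-graded $\uz$-modules, and let $\cC_S$ be its deformation \cite{AJS} over the completion $S$ of $\C[T]$ at $1$. The lattice $\ell\Lambda$ acts on the center of $\cC$, and $Z(\cC)^{\ell\Lambda}=Z(\uz)^T$.

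On the geometric side, let $Y$ be the ind-variety denoted ${}^0\mathcal Gr^\zeta_{\gamma_\ell}$ in \cite{BBSV}. It is the affine Spaltenstein fiber of a split element $st^\ell$, with $s$ regular, in the $\zeta$-fixed locus of the affine Grassmannian of the dual group. It is a disjoint union of pieces $Y^\omega$, one for each block $\uz^\omega$. The piece $Y^0$ attached to the principal block is an affine Springer fiber in the affine flag manifold. The dual torus $T^\vee$ acts on $Y$, and the group $\Wex=W\ltimes\ell\Lambda$ acts on $H^\bullet(Y)$. By \cite[Thm.~A]{BBSV} there is an isomorphism
\begin{equation}\label{eq:BBSV}
H^\bullet_{T^\vee}(Y)_{\hat 0}\simeq Z(\cC_S)
\end{equation}
from the completed equivariant cohomology, which matches restriction to the fixed points with the action on baby Verma modules. Its reduction is an algebra homomorphism
$$\ba:H^\bullet(Y)\to Z(\cC).$$
Conjecture A of \cite{BBSV} says that $\ba$ is an isomorphism, and that it restricts to isomorphisms
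\begin{equation}\label{eq:conj}
H^\bullet(Y)^{\ell\Lambda}\simeq Z(\uz)^T,\qquad H^\bullet(Y)^{\Wex}\simeq Z(\uz)^G.
\end{equation}
Our first result is the conjecture in type $A$.

\begin{thmA}[Theorem \ref{thm:A}]
Let $G=SL_n$. The map $\ba$ is an isomorphism and restricts to both isomorphisms \eqref{eq:conj}. The group $G$ acts trivially on $Z(\uz)$, and
$$\dim Z(\uz^0)=(n+1)^{n-1},\qquad \dim Z(\uz)=\frac1{(n+1)\ell}\binom{(n+1)\ell}{n}.$$
\end{thmA}

The triviality of the action and the first formula were conjectured by Lachowska and Qi \cite{LQ1,LQ3}. The second formula is due to I.~Frenkel, see \cite{LQ2}. They were known for $n\le5$ by explicit computation \cite{LQ1,LQ2,HV}.

Our second result is that type $A$ is the only case.

\begin{thmB}[Theorem \ref{thm:B}]
If $G$ is not of type $A$, then $\ba$ is neither injective nor surjective. It already has a nonzero kernel on $H^\bullet(Y^0)^{\ell\Lambda}$.
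\end{thmB}

This contradicts the assertion that $\ba$ is always injective, which is made in \cite[Thm.~A]{BBSV} and quoted in \cite{BBMY}. The proof in \cite{BBSV} takes for granted that $Z(\cC_S)\otimes_S\C\to Z(\cC)$ is injective. That is automatic over a discrete valuation ring, but not over $S$. The isomorphism \eqref{eq:BBSV} is not affected, and we use it.

Our third result shows that the prediction for the dimension of the $G$-invariants survives.

\begin{thmC}[Theorem \ref{thm:C}]
In any type, $\ba$ is injective on $H^\bullet(Y)^{\Wex}$, and for each block
$$\dim Z(\uz^\omega)^G=\dim H^\bullet(Y^\omega)^{\Wex}.$$
\end{thmC}

The right hand side is computed in \cite{BL}, \cite[Thm.~C]{BBSV} and \cite{HKL}. It follows that $\dim Z(\uz^0)^G=(h+1)^r$. If $\ell$ is also prime to the coefficients of the highest root, it follows that
\begin{equation}\label{eq:dim}
\dim Z(\uz)^G=\frac1{|W|}\prod_{i=1}^r\big((h+1)\ell-h+e_i\big),
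\end{equation}
where the $e_i$ are the exponents of $W$. These equalities had been checked in low rank \cite{HV,HKL}.

\subsection{Ingredients of proofs}
We work with the trace $N$ of the category of projective objects in $\cC_S$. It is dual to the center, and unlike the center it commutes with base change. In \S\ref{sec:trace} we show that $\ba$ is the transpose of a character map from $N$ to the homology of $Y$. The conjecture then becomes a question about the flatness of $N$ over $S$.

In \S\ref{sec:springer} we use the noncommutative Springer resolution \cite{BM} to extend $N$ to a $G$-equivariant module $\cR$ on the variety of commuting pairs in $\g\times G$. A dimension count shows that $\cR$ is flat over $\g/\!/G$. The module $\cR$ is a version of Ginzburg's isospectral commuting variety \cite{Gi}, and its flatness is close to results of Ginzburg and of Propp \cite{Pr}, see also \cite{SY}. We give a direct proof. Theorem C follows by computing the covariants of $\cR$ with values in $\C$ and in $\g$.

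For Theorem A, we use the $\mathfrak{sl}_2$-categorifications of Chuang and Rouquier \cite{CR} and extremal vectors in the sense of Kashiwara \cite{Ka} to show that $\cR$ is generated by its invariants. This step is inspired by the study of traces of categorical actions in \cite{SVV,BHLW}. Then $N$ is identified with the covariants with values in $(\C^n)^{\otimes n}$, which form a flat module.

For Theorem B, we use that covariants satisfy vanishing conditions along the walls, as in Broer's work \cite{Br}. In types $B_2$, $G_2$ and $D_4$ these conditions prevent an explicit homology class from being a character. The other types are reduced to these three by passing to a Levi subgroup.

\subsection{Perspectives}
Outside type $A$, Theorem C shows that $\ba(H^\bullet(Y)^{\Wex})$ and $Z(\uz)^G$ are subalgebras of $Z(\uz)$ of the same dimension. We do not prove that they coincide. We also do not discuss the bigraded refinement of the conjecture in \cite{LQ1}.

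\subsection{Notation}
Our $G$ is the group $\check G$ of \cite{BBSV}. Fix a Borel subgroup $B\supset T$, and let $\g,\fb,\ft$ be the Lie algebras. We identify $\ft$ with $\ft^*$ by an invariant form. Set
$$R=\C[\ft],\qquad \sP=\C[\ft\times T]=R[\Lambda],\qquad I_\alpha=(\alpha,\,e^\alpha-1)\subset\sP$$
for each root $\alpha$. The exponential identifies $S$ with the completion of $R$ at $0$. Let $\fm_S$ be its maximal ideal and $K$ its fraction field. For $t\in T$, let $\fm_t$ be the maximal ideal of $(0,t)$ in $\sP$ or in $S[\Lambda]$, and set $\fm=\fm_1$. The group $\Wex$ acts on $\Lambda$ by the dot action, and its orbits label the blocks. We write $\Delta(\lambda)$ for the baby Verma modules in $\cC$ and $\cC_S$, and $\langle\nu\rangle$ for the shift of weights by $\ell\nu$.

\section{Traces and the homology of affine Springer fibers}\label{sec:trace}

\subsection{Traces}
Let $A$ be a commutative ring and $\sB$ a $\Lambda$-graded $A$-algebra which is finite over $A$. Define the $A[\Lambda]$-module
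$$\Tr(\sB)=\sB[\Lambda]\,\big/\,\langle ab-e^\mu ba\ ;\ \mu\in\Lambda,\ a\in\sB_\mu,\ b\in\sB\rangle.$$
It is finitely generated, it inherits a grading $\Tr=\bigoplus_\nu\Tr_\nu$ from $\sB$, and it commutes with base change. Setting $e^\mu=1$ gives the cocenter $HH_0(\sB)$.

Equivalently, $\Tr_\nu(\sB)$ is spanned by the morphisms $P\to P\langle\nu\rangle$, with $P$ finitely generated graded projective, modulo cyclic permutation of composites. The lattice acts by shifts. Hence $\Tr$ is a graded Morita invariant, and it is functorial for functors which preserve projectives and commute with shifts. If $\sB$ is free over $A$ and has a symmetrizing form of degree zero, this form gives an isomorphism
\begin{equation}\label{eq:dual}
\Hom(\id,\langle\nu\rangle)\simeq\Hom_A(\Tr_{-\nu}(\sB),A),
\end{equation}
where the left side consists of natural transformations on the category of graded modules.

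The block $\cC_S^\omega$ is the category of graded modules over $\sB^\omega_S=\bigoplus_\nu\Hom(P,P\langle\nu\rangle)$, where $P$ is a projective generator up to shifts. The reduction of $\sB_S^\omega$ is Morita equivalent to $\uz^\omega$. The De Concini--Kac algebra is a symmetric Frobenius extension of its $\ell$-center, with a form of weight zero \cite[\S6]{BGS}. So \eqref{eq:dual} applies to $\sB^\omega_S$ and to its reduction. Set
$$N^\omega=\Tr_0(\sB_S^\omega),\qquad N=\bigoplus_\omega N^\omega.$$
Then $Z(\cC_S)=\Hom_S(N,S)$ and $Z(\cC)=(N/\fm_SN)^*$.

For finite dimensional $\Uz$-modules $P,P'$, the group $G$ acts on $\Hom_{\uz}(P,P')$ through the quantum Frobenius map, compatibly with composition. The projective $\Uz$-modules restrict to a generating set of projective $\uz$-modules. Thus $G$ acts on $HH_0(\uz^\omega)$, with weights given by the grading of $\Tr$. Its character is dual to that of $Z(\uz^\omega)$, and $HH_0(\uz^\omega)^T=N^\omega/\fm N^\omega$.

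\subsection{The character map}
For an endomorphism $f$ of a projective object $P\in\cC_S$, set
$$\chi(f)=\sum_{\lambda\in\Lambda}\tr\big(f\,|\,\Hom(P,\Delta(\lambda))\big)\,[\lambda]\ \in\ \bigoplus_{\lambda\in\Lambda}S\,[\lambda].$$
This defines a map on $N$. It becomes bijective over $K$, because $\cC_K$ is semisimple.

An \emph{$\alpha$-string} is an orbit in $\Lambda$ of the group generated by $s_\alpha$ and the translation by $\ell\alpha$. It is \emph{regular} if $\langle\lambda+\rho,\alpha^\vee\rangle\notin\ell\Z$ for its elements $\lambda$. A regular string consists of two $\ell\Z\alpha$-orbits, its \emph{halves}, whose elements alternate.

We recall the projective objects over $S_\fp$ for a prime $\fp$ of height one, see \cite[\S\S8--9]{AJS} and \cite[\S4.1]{BBSV}. If $\fp$ is not generated by a root, the indecomposable projectives are the baby Verma modules. If $\fp=(\alpha)$, they are the $\Delta(\lambda)$ with $\lambda$ in a non-regular $\alpha$-string, and one extension of $\Delta(\lambda)$ and $\Delta(\lambda')$ for each adjacent pair $\lambda,\lambda'$ in a regular $\alpha$-string. The endomorphism ring of this extension is $\{(a,b)\in S_\fp^2\,;\,a\equiv b \bmod\alpha\}$.

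Define $\sH=\bigcap_\fp\chi(N)_\fp$, the intersection over all primes of height one. By the above, $\sH$ consists of the finite sums $\sum n_\lambda[\lambda]$, with $n_\lambda\in S$, such that for each regular $\alpha$-string the sums of the $n_\lambda$ over the two halves are congruent modulo $\alpha$. The group $\Wex$ acts on $\sH=\bigoplus_\omega\sH^\omega$ by $w(n[\lambda])=w(n)[w\bullet\lambda]$. In the principal block we write $n[w\bullet0+\ell\eta]$ as the function on $W$ with value $ne^\eta$ at $w$ and $0$ elsewhere. Then
\begin{equation}\label{eq:H0}
\sH^0=\{(n_w)\in\Fun(W,S[\Lambda])\ ;\ n_w\equiv n_{s_\alpha w}\bmod I_\alpha\ \text{ for all }w,\alpha\}.
\end{equation}

\begin{proposition}\label{prop:transpose}\hfill
\begin{enumerate}
\item[(a)] There is a $\Wex$-equivariant isomorphism $\sH\simeq H_\bullet^{T^\vee}(Y)\otimes_RS$, compatible with blocks. In particular $\sH$ is free over $S$.
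\item[(b)] For a suitable symmetrizing form, $\ba$ is the transpose of the reduction
$$\bar\chi:N/\fm_SN\to\sH/\fm_S\sH=H_\bullet(Y).$$
\end{enumerate}
\end{proposition}

\begin{proof}
We use \cite[\S2.3]{BBSV}. Since $Y$ is paved by affine spaces, $H_\bullet^{T^\vee}(Y)\otimes_RS$ is free, so it is the intersection of its localizations at the primes of height one. The fixed points of $T^\vee$ are labelled by $\Lambda$. The one dimensional orbits in the direction $\alpha$ form one infinite chain of projective lines for each regular $\alpha$-string. By localization, compare \cite[\S9]{GKM}, the homology consists of the finitely supported families $(m_\lambda)$ in $K$ with the following two properties. The poles of $m_\lambda$ are simple, and lie along the roots $\alpha$ for which the $\alpha$-string of $\lambda$ is regular. The residues along $\alpha$ add up to zero on each regular $\alpha$-string.

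Set $c_\alpha(\lambda)=\zeta^{(\lambda+\rho,\alpha)}-\zeta^{-(\lambda+\rho,\alpha)}$. Let $\delta_\lambda$ be the product of the $c_\alpha(\lambda)/\alpha$ over the positive roots with $c_\alpha(\lambda)\ne0$. We have $\delta_{w\bullet\lambda}=w(\delta_\lambda)$ for all $w\in\Wex$. In particular $\delta_\lambda$ has opposite residues on the two halves of a regular string. So $(n_\lambda)\mapsto(\delta_\lambda n_\lambda)$ is the isomorphism in (a).

Since $S$ is normal, each $S$-linear form on $N$ extends uniquely to $\sH$. Hence the symmetrizing form is a free generator of the $Z(\cC_S)$-module $\Hom_S(\sH,S)$. By (a) and \eqref{eq:BBSV}, so is the form $n\mapsto\sum\delta_\lambda n_\lambda$. Both forms are invariant under shifts, so they differ by an invariant central unit. We may therefore take the second one as the symmetrizing form, and (b) follows.
\end{proof}

\begin{corollary}\label{cor:flat}\hfill
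\begin{enumerate}
\item[(a)] If $N_{\fm_t}$ is flat over $S$ for all $t\in T$, then $\ba$ is bijective.
\item[(b)] If $\chi(N^0)_\fm$ is not flat over $S$, then $\ba$ is not surjective, and it is not injective on $H^\bullet(Y^0)^{\ell\Lambda}$.
\end{enumerate}
\end{corollary}

\begin{proof}
A flat $S$-module is torsion free and equals the intersection of its localizations at the primes of height one. So in (a) the map $\chi:N\to\sH$ is bijective at each $\fm_t$, and $\bar\chi$ is bijective.

In (b), the module $C=\sH^0/\chi(N^0)$ is finitely generated over $S[\Lambda]$ and torsion over $S$, and $C_\fm\neq0$. Hence $C/\fm C\ne0$, and the dual of $C/\fm C$ is the kernel of $\ba$ on $H^\bullet(Y^0)^{\ell\Lambda}$. The local criterion of flatness gives $\Tor_1^S(C,\C)\ne0$. This group is the kernel of $\chi(N^0)/\fm_S\to\sH^0/\fm_S$, so $\bar\chi$ is not injective.
\end{proof}

\subsection{Translation functors}
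An element $z$ of the Harish-Chandra center $\C[T/W]$ acts on $\Delta(\lambda)\in\cC_S$ by the function $x\mapsto z(\exp(2x)\zeta^{2(\lambda+\rho)})$. Let $\hat z\in S$ be this function for $\lambda=0$. Then $z$ acts on $\Delta(w\bullet0+\ell\eta)$ by $w(\hat z)$. The elements $\hat z$ are dense in $S$, because $T\to T/W$ is \'etale at $\zeta^{2\rho}$.

Represent a block by a weight $\omega$ in the closed fundamental alcove. Its stabilizer $W_\omega$ maps isomorphically onto a reflection subgroup of $W$. We have the biadjoint translation functors $\tout:\cC^\omega_S\to\cC^0_S$ and $\ton:\cC^0_S\to\cC^\omega_S$, see \cite[\S7]{AJS}. For $y\in\Wex$ we have $\ton\Delta(y\bullet0)=\Delta(y\bullet\omega)$, and $\tout\Delta(y\bullet\omega)$ is filtered by the $\Delta(yv\bullet0)$ with $v\in W_\omega$.

\begin{lemma}\label{lem:transl}
The functors $\tout$ and $\ton$ induce $S[\Lambda]$-linear maps between $N^\omega$ and $N^0$, $\Wex$-equivariant maps between $\sH^\omega$ and $\sH^0$, and $G$-equivariant maps between $HH_0(\uz^\omega)$ and $HH_0(\uz^0)$. These maps commute with $\chi$, and $\ton\tout$ acts by the scalar $|W_\omega|$.
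\end{lemma}

\begin{proof}
Over $K$ the maps are $[y\bullet\omega]\mapsto\sum_v[yv\bullet0]$ and $[y\bullet0]\mapsto[y\bullet\omega]$. They are $\Wex$-equivariant, and they preserve $\sH$ by its definition. The maps on cocenters are $G$-equivariant because the functors are summands of tensor products with $\Uz$-modules. It remains to prove that $\ton\tout\simeq\id^{\oplus m}$ on projectives, where $m=|W_\omega|$.

Choose $z_1,\dots,z_m\in\C[T/W]$ such that the $\hat z_i$ form a basis of $S$ over $S^{W_\omega}$. By adjunction they define a morphism $\id^{\oplus m}\to\ton\tout$. It is enough to check that it is invertible on each $\Delta=\Delta(y\bullet\omega)$. The module $\ton\tout\Delta$ is filtered by $m$ copies of $\Delta$, and $\Ext^1(\Delta,\Delta)=0$. So we must show that the $z_i$ form an $S$-basis of $\Hom(\Delta,\ton\tout\Delta)=\End(\tout\Delta)$.

This ring embeds in $\Fun(W_\omega,S)$. If $yW_\omega y^{-1}$ contains a reflection $s$ in the direction $\alpha$, then $\Delta$ and $\tout\Delta$ are projective over $S_{(\alpha)}$. Hence every endomorphism $(a_v)$ satisfies $a_v\equiv a_{v'}$ modulo $\alpha$ when $yv'=syv$. These congruences describe the equivariant cohomology $S\otimes_{S^{W_\omega}}S$ of a flag variety with Weyl group $W_\omega$, and the $z_i$ are a basis of that ring.
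\end{proof}

\section{The noncommutative Springer resolution}\label{sec:springer}

\subsection{Comparison with the quantum group}
Let $\tilde\g$ be the variety of pairs $(\fb',x)$, with $\fb'$ a Borel subalgebra and $x\in\fb'$. Let $\tilde\cN\to\cN$ be the Springer resolution, so that $\tilde\cN$ is the zero fiber of $\tilde\g\to\ft$. We use the following two theorems. In both, $k$ is an algebraically closed field of large characteristic.

(1) \cite[\S\S1.5--1.6, \S5.2]{BM}. There is a $G\times\mathbb G_m$-equivariant tilting generator $\cE$ on $\tilde\g$, defined over $\Z[1/h!]$, which restricts to a tilting generator on $\tilde\cN$. The algebra $\cA=\End(\cE)$ is finitely generated and projective over $\C[\g]$. It is flat over $R$, and $\cA_0=\cA\otimes_R\C$ equals $\End(\cE|_{\tilde\cN})$. Over $k$, the completion of $\cA$ at $0\in\g$ is Morita equivalent to the completion of $U(\g_k)$ at the central character of the trivial module. This equivalence is linear over the Frobenius center and compatible with the gradings by weights.

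(2) \cite[\S\S14--16]{AJS}. There are an integer $c>0$ and a $Q$-graded algebra, finite over $\Z[1/c][\ft]$, with the following properties. Its base change to $S$ is graded Morita equivalent to $\sB_S^0$, linearly over $S$. Its base change to $k[[\ft]]$ is, in the same sense, equivalent to the deformed principal block of $G_1T$-modules.

The last block is obtained from the completion of $U(\g_k)$ in (1) by restricting the Frobenius center to the Cartan subalgebra. Set
$$\cA_\ft=\cA\otimes_{\C[\g]}\C[\ft],\qquad \sN=\Tr_0(\cA_\ft).$$
We view $\cA_\ft$ as an $R$-algebra through the inclusion $\ft\subset\g$, and $\sN$ as a $\sP$-module accordingly.

\begin{proposition}\label{prop:compare}
For each $t\in T$, the completions of $\Tr(\sB^0_S)$ and $\Tr(\cA_\ft)$ at $\fm_t$ are isomorphic as graded modules, up to an automorphism of $S$.
\end{proposition}

\begin{proof}
Both traces come by base change from finitely generated graded modules over $\Z[1/c][\ft\times T]$, after enlarging $c$. By (1) and (2), these two modules become isomorphic over $k[[\ft]][\Lambda]$, up to an automorphism of $k[[\ft]]$.

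Fix $j\ge1$. By generic freeness, the two quotients by $\fm_t^j$ spread out to free modules over a finitely generated subring $O\subset\C$. The pairs formed by an automorphism of $S/\fm_S^j$ and a semilinear graded isomorphism between the quotients are the points of a scheme of finite type over $O$. It has points over a dense set of closed points of $\operatorname{Spec}O$, so it has a complex point. As $j$ varies, the sets of complex points form an inverse system of torsors under algebraic groups. Such a system satisfies the Mittag-Leffler condition, so its limit is not empty.
\end{proof}

\subsection{The twisted trace}
Let $\cA[G]$ be the space of regular maps $G\to\cA$. Make it an $\cA$-bimodule by $(a\phi b)(g)=a\,\phi(g)\,g(b)$, and set
$$\cR=HH_0(\cA,\cA[G]).$$
This is a finitely generated $G\times\mathbb G_m$-equivariant module over $\C[\g\times G]$, where $\C[\g]$ acts on the left and $G$ acts on itself by conjugation. It is killed by the equations $gx=x$. From the definitions,
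$$\cR|_{\ft\times T}=\Tr(\cA_\ft).$$
The ring $R$ acts on $\cR$ through $\tilde\g\to\ft$, extending the action of $R^W=\C[\g]^G$.

\begin{proposition}\label{prop:free}
The $R$-module $\cR$ is free.
\end{proposition}

\begin{proof}
The module $\cR$ is graded and bounded below, so it is enough to show that $\Tor^R_1(\cR,\C)=0$. The Hochschild complex of the $R$-algebra $\cA$ with coefficients in $\cA[G]$ consists of flat $R$-modules. Hence $\Tor_1^R(\cR,\C)$ is a quotient of $HH_1(\cA_0,\cA_0[G])$.

Let $d=\dim\cN$ and $\cA_0^e=\cA_0\otimes\cA_0^{\rm op}$. The bundle $\cE\boxtimes\cE^*$ is a tilting generator on the smooth variety $\tilde\cN\times\tilde\cN$, and the bimodule $\cA_0$ corresponds to the structure sheaf of the diagonal. So this bimodule is perfect. Since $\tilde\cN$ has trivial canonical bundle, $\operatorname{RHom}_{\cA_0^e}(\cA_0,\cA_0^e)=\cA_0[-d]$. Thus $\cA_0$ has a resolution of length $d$ by finitely generated projective bimodules.

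It follows that $HH_\bullet(\cA_0,\cA_0[G])$ is computed by a complex of length $d$ whose terms are summands of finite sums of copies of $\cA_0[G]$. These are maximal Cohen--Macaulay modules on $\cN\times G$. The homology is supported on the set $\{(x,g)\,;\,gx=x\}$. This set has dimension $\dim G$, because $\cN$ has finitely many orbits, so its codimension is $d$. By the acyclicity lemma of Peskine and Szpiro \cite{PS}, the complex is exact in positive degrees.
\end{proof}

\subsection{Covariants}\label{sec:cov}
Let $X$ be the variety of triples $(\fb',x,g)$, where $x\in\fb'$ and $g$ lies in the Borel subgroup of $\fb'$ and fixes $x$. To $\phi\in\cA[G]$ we attach the function
$$(\fb',x,g)\mapsto\tr\big(\phi(g)\circ g\ |\ \cE_{(\fb',x)}\big).$$
This defines a $G$-equivariant map $\cR\to\C[X]$. Restricting further to $\{w\fb\}\times\ft\times T$ gives maps $\ch_w:\cR\to\sP$ for $w\in W$. They induce a $\sP$-linear map
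$$\ch_\bullet:\sN\to\Fun(W,\sP).$$
We abbreviate $\ch=\ch_1$. This map is $R$-linear on $\cR$.

For a finite dimensional $G$-module $L$, set $M_L=(L\otimes\cR)^G$. It is a free $R$-module by Proposition \ref{prop:free}.

Over the regular locus of $\ft$, the algebra $\cA_\ft$ is a product of graded matrix algebras indexed by $W$. So there its trace has weight zero and $\ch_\bullet$ is bijective. Over the regular semisimple locus of $\g$, the scheme $\{gx=x\}$ is $G\times^{N_G(T)}(\ft^{\rm reg}\times T)$. Hence the two maps
\begin{equation}\label{eq:generic}
M_L\to(L^T\otimes\sN)^W,\qquad \ch:M_L\to L^T\otimes\sP
\end{equation}
become bijective when the discriminant is inverted. Since $M_L$ is free, both are injective. Finally, set
$$\sM=\{f\in\ft\otimes\sP\ ;\ \alpha(f)\in I_\alpha\text{ for all roots }\alpha\}.$$

\begin{lemma}\label{lem:cov}\hfill
\begin{enumerate}
\item[(a)] The map $\ch:\cR^G\to\sP$ is bijective.
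\item[(b)] We have $\ch(M_\g)\supset\sM$.
\item[(c)] Let $n\in\bigcap_\alpha I_\alpha$. The function on $W$ with value $n$ at $1$ and $0$ elsewhere lies in $\ch_\bullet(\sN)_\fp$ for every prime $\fp\subset R$ of height one.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $p\in(\cA\otimes\End V)^G$ be an idempotent, where $V$ is a $G$-module. The map $g\mapsto\tr_V(p\cdot(1\otimes g))$ is an invariant element of $\cA[G]$. Its image under $\ch$ is the character of $T$ on the fiber of $p(\cE\otimes V)$ at $(\fb,0)$. Since $\cE$ is a tilting generator and $G$ is reductive, every equivariant line bundle on $\tilde\g$ is quasi-isomorphic to a finite complex of such summands. So $\ch(\cR^G)$ contains all $e^\lambda$, and it is an $R$-module.

(b) By (a), $\ch(M_\g)$ contains the $\sP$-module $\sM'$ spanned by the restrictions to $\ft\times T$ of the equivariant maps $\g\times G\to\g$. Since $\ch(M_\g)$ is free over $R$, it suffices to prove that $\sM\subset\sM'_\fp$ for each prime $\fp\subset R$ of height one.

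The gradients of the basic invariants of $\g$ have determinant $\prod_{\alpha>0}\alpha$ on $\ft$, up to a scalar. So they span $\ft\otimes\sP_\fp$ if $\fp$ is not generated by a root. If $\fp=(\alpha)$, they span the set of $f$ with $\alpha(f)\in\alpha\sP_\fp$. In that case we need one more element, with $\alpha(f)$ congruent modulo $\alpha$ to a unit times $e^\alpha-1$.

Choose a simple module $V$ with an extremal weight $\lambda$ such that $\langle\lambda,\alpha^\vee\rangle=1$. For $j\geq0$, the linear form $\xi\mapsto\tr_V(\xi x^jg)$ defines an equivariant map $\g\times G\to\g^*=\g$. Its restriction to $\ft\times T$ is $\sum_\mu\dim V_\mu\cdot\mu(x)^je^\mu\,\mu$. The only weights of $V$ that agree with $\lambda$ on $\ker\alpha$ are $\lambda$ and $\lambda-\alpha$. By interpolation, some $R_\fp$-linear combination of these maps is congruent modulo $\alpha$ to $e^\lambda\lambda+e^{\lambda-\alpha}(\lambda-\alpha)$. Its pairing with $\alpha^\vee$ is $e^\lambda-e^{\lambda-\alpha}$, as required.

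(c) By (a), $\ch_\bullet(\sN)$ contains the $\sP$-algebra spanned by the functions $w\mapsto w(f)$ with $f\in\sP$. Over $R_\fp$, the graphs in $\ft\times\ft$ of two distinct elements $w,w'$ are disjoint, unless $\fp=(\alpha)$ and $w'=s_\alpha w$. If $\fp$ is not generated by a root, this algebra therefore contains all functions. If $\fp=(\alpha)$, it contains the characteristic function of $\{1,s_\alpha\}$. Multiply the latter by $w\mapsto w(f)-s_\alpha(f)$. We get the function supported at $1$ with value $f-s_\alpha(f)$, and these values generate $I_\alpha$.
\end{proof}

\section{Center and cohomology}

Let $y:G\to\g$ be an equivariant map with $y(\exp\xi)=\xi+O(\xi^2)$. For instance, take a multiple of the map dual to $\xi\mapsto\tr_V(\xi g)$ for a nontrivial module $V$. It sends $T$ to $\ft$. Since $G$ is simply connected, $\alpha\circ y$ is divisible by $e^\alpha-1$ on $T$.

\subsection{The invariant part of the center}

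\begin{theorem}\label{thm:C}
For each $\omega$, the map $\bar\chi$ induces an isomorphism
$$HH_0(\uz^\omega)^G\simeq H_\bullet(Y^\omega)_{\Wex}.$$
Hence $\ba$ is injective on $H^\bullet(Y)^{\Wex}$, and $\dim Z(\uz^\omega)^G=\dim H^\bullet(Y^\omega)^{\Wex}$.
\end{theorem}

\begin{proof}
The last sentence follows from the first by Proposition \ref{prop:transpose}. By Lemma \ref{lem:transl}, the map for $\omega$ is a retract of the map for the principal block. So we assume that $\omega=0$.

\smallskip
\emph{Step 1: the target.} We have $H_\bullet(Y^0)_{\Wex}=(\sH^0/\fm\sH^0)^W$. By \eqref{eq:H0}, evaluation at $1\in W$ gives isomorphisms
$$(\sH^0)^W\simeq S[\Lambda],\qquad(\ft\otimes\sH^0)^W\simeq S\otimes_R\sM.$$
The ideal $\fm$ is generated by the coordinates of $x\in\ft$, the coordinates of $y$, and the set $\C[T]^W_+$ of invariant functions vanishing at $1$. Let $\sI\subset\sP$ be the ideal generated by $\C[T]^W_+$ and by the scalar products $(f,x)$ and $(f,y)$ with $f\in\sM$. It contains the basic invariants of $R$, by Euler's formula. Taking invariants, we get
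$$H_\bullet(Y^0)_{\Wex}\simeq\sP/\sI.$$

\emph{Step 2: the upper bound.} Let $\mathfrak n$ be the ideal of $(0,1)$ in $\C[\g\times G]$. By Proposition \ref{prop:compare}, the $G$-modules $HH_0(\uz^0)$ and $\cR/\mathfrak n\cR$ have the same character. The space $(\mathfrak n\cR)^G$ contains $\C[G]^G_+\cR^G$, and it contains $(m,x)$ and $(m,y)$ for all $m\in M_\g$. By Lemma \ref{lem:cov}(a) and (b), the space $\cR^G/(\mathfrak n\cR)^G$ is thus a quotient of $\sP/\sI$. So $\dim HH_0(\uz^0)^G\le\dim\sP/\sI$.

\smallskip
\emph{Step 3: surjectivity.} Let $M$ be a finite dimensional $\Uz$-module. Let $P\in\cC_S$ be the principal component of $\Delta((\ell-1)\rho)\otimes M$. It is projective, and its reduction is a projective $\Uz$-module. So for each $z\in\C[T/W]$ the class of $z|_P$ reduces to a $G$-invariant element of $HH_0(\uz^0)$.

The multiplicity of $\Delta((\ell-1)\rho+\nu)$ in the tensor product is $\dim M_\nu$. Replace $M$ by a virtual module whose character is the $W$-orbit sum of $\rho+\ell\eta$. Then $\chi(z|_P)$ is the translate by $\ell\rho$ of the $W$-invariant element $(n_w)\in\sH^0$ with $n_1=\hat z\,e^\eta$. The elements $\hat z\,e^\eta$ span $\sP/\sI$, because the $\hat z$ are dense in $S$. So the map is surjective, and by Step 2 it is bijective.
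\end{proof}

\subsection{Type $A$}
In this subsection $G=SL_n$.

\begin{proposition}\label{prop:weight}
If $\nu\ne0$, every natural transformation $\id\to\langle\nu\rangle$ on $\cC$ is zero.
\end{proposition}

\begin{proof}
The weights of an indecomposable module lie in one coset of $Q$, and $\ell$ is prime to $n$. So we may assume that $\nu\in Q$. We may then replace $\cC$ by the category $\cV$ of finite dimensional $\Z^n$-graded $\uz$-modules. This is a ribbon category.

\smallskip
\emph{Step 1: the categorical action.} By the linkage principle $\cV=\bigoplus_\mu\cV_\mu$, where $\mu=(\mu_a)_{a\in\Z/\ell}$ runs over the compositions of $n$. Here $\Delta(\lambda)\in\cV_\mu$ if $\mu_a$ is the number of $k$ with $\lambda_k-k+1\equiv a$. The summands with $\mu_a=n$ for some $a$ are the Steinberg blocks. They are semisimple.

Let $V$ be the vector representation. The module $V\otimes\Delta(\lambda)$ is filtered by the $\Delta(\lambda+\epsilon_k)$. By the formula for the ribbon twist, the square of the braiding acts on the $k$-th subquotient by $\zeta^{2(\lambda_k-k+1)}$. Let $E_a$ be the generalized eigenspace of this operator on the functor $V\otimes-$, for the eigenvalue $\zeta^{2a}$. It is the component which decreases $\mu_a$ and increases $\mu_{a+1}$. So it is biadjoint to a summand $F_a$ of $V^*\otimes-$. The square of the braiding and the braiding of $V\otimes V$ generate actions of the affine Hecke algebras with parameter $\zeta^2$.

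On the span of the classes $[\Delta(\lambda)]$, the functors $E_a,F_a$ act as the Chevalley generators $e_a,f_a$ of $\mathfrak{sl}_\ell[u^{\pm1}]$ on $(\C^\ell[u^{\pm1}])^{\otimes n}$. The group $K_0(\cV)$ is free over the group ring of the shifts, and this span has full rank. So $\mathfrak{sl}_\ell[u^{\pm1}]$ acts on $K_0(\cV)_\C$, and $\cV_\mu$ has weight $\mu$. Each pair $(E_a,F_a)$ is thus an $\mathfrak{sl}_2$-categorification, as in \cite[\S7.5]{CR}. All of this structure commutes with $\langle\nu\rangle$.

\smallskip
\emph{Step 2: an extremal vector.} Call a simple object \emph{marked} if it is a composition factor of the image of $z_M$, for some natural transformation $z:\id\to\langle\nu\rangle$ and some object $M$. Suppose that marked objects exist. Choose a marked object $L\in\cV_\mu$ with $\sum_a\mu_a^2$ maximal. It does not lie in a Steinberg block, since such a block is semisimple and no simple object is isomorphic to its shift.

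By maximality, Lemma \ref{lem:sl2} applies to each pair $(E_a,F_a)$. It shows that $[L]$ is killed by $e_a$ if $\mu_{a+1}\ge\mu_a$, and by $f_a$ if $\mu_{a+1}\le\mu_a$. It also shows that the reflection $\exp(e_a)\exp(-f_a)\exp(e_a)$ takes $[L]$ to $\pm[L']$, where $L'$ is marked and the weight of $L'$ is a permutation of $\mu$. So $L'$ satisfies the same maximality condition, and we can iterate.

Up to a scalar, each real root vector is conjugate to some $e_a$ by a product of these reflections. Hence $[L]$ is killed by $E_{ij}u^k$ for all $k\in\Z$ and all matrix units $E_{ij}$ with $i\neq j$ and $\mu_i\ge\mu_j$. Order $\Z/\ell$ so that $\mu$ is decreasing. By the PBW theorem, all weights of the submodule generated by $[L]$ are at most $\mu$ in the dominance order. The set of these weights is stable under permutations, so it contains no Steinberg weight. Therefore $V^{\otimes k}\otimes L$ has no Steinberg component, for any $k\ge0$.

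\smallskip
\emph{Step 3: the contradiction.} The functor sending $M$ to the Steinberg component of $M\otimes L$ is exact. It is nonzero on $M=\mathrm{St}\otimes L^*$, where $\mathrm{St}$ is a Steinberg module. So it is nonzero on some simple module. After a shift, the highest weight of this simple module is a partition. The module is then a subquotient of a tensor product of exterior powers of $V$, hence of some $V^{\otimes k}$. This contradicts Step 2.
\end{proof}

\begin{proposition}\label{prop:N}
The $R^W$-module $\sN$ is free.
\end{proposition}

\begin{proof}
We first show that the image of $\cR^G$ generates $\sN$ over $\sP$. Let $t\in T$. By Proposition \ref{prop:weight}, \eqref{eq:dual} and Proposition \ref{prop:compare}, the torus $T$ acts trivially on the fiber of $\cR$ at $(0,t)$. So this fiber is $\sN/\fm_t\sN$, and the connected reductive group $Z_G(t)$ acts trivially on it. The orbit of $(0,t)$ is closed in $\g\times G$. Restricting $\cR$ to this orbit and taking invariants, we see that $\cR^G$ surjects onto the fiber. The claim follows from the graded Nakayama lemma.

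Now let $L=(\C^n)^{\otimes n}$, and let $v_1,\dots,v_n$ be the standard basis of $\C^n$. Define $\pi:M_L\to\sN$ by taking the coefficient of $v_1\otimes\dots\otimes v_n$ and restricting to $\ft\times T$. Up to sign, $W$ permutes a basis of $L^T$ simply transitively. So an element of $(L^T\otimes\sN)^W$ is determined by this coefficient, and $\pi$ is injective by \eqref{eq:generic}.

The module $M_L$ is stable under the matrices $x$ and $g^{\pm1}$ acting on the $k$-th tensor factor. The map $\pi$ turns these operators into multiplication by the diagonal entries $x_k$ and $t_k^{\pm1}$. So the image of $\pi$ is a $\sP$-submodule. It contains the image of $\cR^G$, because $M_L\supset\wedge^n\C^n\otimes\cR^G$. Hence $\pi$ is bijective. It is $R^W$-linear, and $M_L$ is free over $R^W$.
\end{proof}

\begin{theorem}\label{thm:A}
For $G=SL_n$ the map $\ba$ is an isomorphism, and it restricts to an isomorphism
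$$H^\bullet(Y)^{\Wex}=H^\bullet(Y)^{\ell\Lambda}\simeq Z(\uz)=Z(\uz)^G.$$
The dimension formulas of Theorem A hold.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:N}, the basic invariants of $R$ form a regular sequence on each $\sN_{\fm_t}$. The linear coordinates generate an ideal with the same radical, so they also form a regular sequence. Thus $\sN_{\fm_t}$ is flat over $R$. By Proposition \ref{prop:compare}, $N^0_{\fm_t}$ is flat over $S$. By Lemma \ref{lem:transl}, so is each $N^\omega_{\fm_t}$. Corollary \ref{cor:flat}(a) shows that $\ba$ is bijective.

Taking $\ell\Lambda$-invariants gives $H^\bullet(Y)^{\ell\Lambda}\simeq Z(\uz)^T$. By Proposition \ref{prop:weight}, the $G$-module $Z(\uz)$ has only the weight zero, so it is trivial. By Theorem \ref{thm:C}, the subspace $H^\bullet(Y)^{\Wex}$ has the same dimension as $Z(\uz)$. The dimension formulas are the cases $G=SL_n$ of $\dim Z(\uz^0)^G=(h+1)^r$ and of \eqref{eq:dim}.
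\end{proof}

\subsection{The other types}

\subsubsection{Admissible polynomials}
Let $V$ be a finite dimensional $G$-module. For a root $\alpha$, let $X_\alpha$ be a root vector and $SL_2^\alpha$ the corresponding subgroup. We have $V^T=\bigoplus_{j\ge0}V^T_{\alpha,j}$, where $V^T_{\alpha,j}$ lies in the isotypic component of the simple $SL_2^\alpha$-module of dimension $2j+1$. The reflection $s_\alpha$ acts on $V^T_{\alpha,j}$ by $(-1)^j$.

Write points of $\ft\times\ft$ as $(x,\xi)$, and let $J_\alpha\subset\C[\ft\times\ft]$ be the ideal generated by $\alpha(x)$ and $\alpha(\xi)$. We call $m\in V^T\otimes\C[\ft\times\ft]$ \emph{admissible} if its component in $V^T_{\alpha,j}$ has coefficients in $J_\alpha^j$, for all $\alpha$ and $j$. The admissible elements form a graded space. It is stable under the diagonal action of $W$, and under the action of $SL_2$ on $\ft\times\ft=\ft\otimes\C^2$.

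\begin{lemma}\label{lem:adm}
If $m:X\to V$ is a $G$-equivariant regular map, then each homogeneous component of the Taylor series $m(\fb,x,\exp\xi)$ is admissible.
\end{lemma}

\begin{proof}
For $\alpha>0$ and $(x,t)\in\ft\times T$, equivariance gives
$$\exp(sX_\alpha)\,m(\fb,x,t)=m\big(\fb,\ x-s\alpha(x)X_\alpha,\ t\exp(s(e^{-\alpha}(t)-1)X_\alpha)\big).$$
The map $m(\fb,-,-)$ extends to a regular map on $\fb\times B$. Comparing the coefficients of $s^j$, we get $X_\alpha^j\,m(\fb,x,t)\in V\otimes I_\alpha^j$. The operator $X_\alpha^j$ preserves the isotypic components and is injective on $V^T_{\alpha,j}$. The lemma follows.
\end{proof}

In types $B_2$ and $G_2$, set $\sigma=\det(x,\xi)$. In type $D_4$, with roots $\pm\epsilon_i\pm\epsilon_j$, set
$$\sigma=\det\big(1,\ x_i^2,\ x_i\xi_i,\ \xi_i^2\big)_{1\le i\le4}.$$
In each case $\sigma$ is homogeneous, $SL_2$-invariant and $W$-alternating. In particular it lies in every $J_\alpha$.

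\begin{proposition}\label{prop:obstr}
Let $G$ be of type $B_2$, $G_2$ or $D_4$. There is no $G$-module $V$ with a $W$-linear map $\pi:V^T\to\C[W]$ and an admissible element $m$ such that $\pi(m)=1\otimes\sigma$.
\end{proposition}

\begin{proof}
Suppose that $V,\pi,m$ exist. We may assume that $m$ is $SL_2$-invariant and homogeneous of the same degree as $\sigma$.

\smallskip
\emph{Types $B_2$ and $G_2$.} Here $m=v\otimes\sigma$ with $\pi(v)=1$. Since $\sigma\notin J_\alpha^2$, the vector $v$ lies in $V^T_{\alpha,0}\oplus V^T_{\alpha,1}$ for every $\alpha$. The set of vectors with this property is $W$-stable.

Let $\varepsilon$ be the character of $W$ equal to $1$ on the reflections in short roots and to $-1$ on the others. The $\varepsilon$-isotypic component $v'$ of $v$ is nonzero, because $\pi(v)=1$. For a short root $\alpha$, the vector $v'$ is fixed by $s_\alpha$, so it lies in $V^T_{\alpha,0}$ and is fixed by $SL_2^\alpha$. These subgroups generate $G$. So $v'$ is fixed by $W$, which is absurd.

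\smallskip
\emph{Type $D_4$, step 1.} The positive roots split into three sets $\Phi_1,\Phi_2,\Phi_3$ of four orthogonal roots. We number them so that $\Phi_1$ contains the highest root $\theta$. The group $W$ permutes the sets $\pm\Phi_k$ through a surjection $W\to\mathfrak S_3$, and the reflections in $\Phi_k$ map to the transposition fixing $k$.

Let $\tau$ be the simple $\mathfrak S_3$-module of dimension two. It is spanned by vectors $a_1,a_2,a_3$ of sum zero, which are permuted by $\mathfrak S_3$. Compose $\pi$ with a surjection $\C[W]\to\tau$, and keep the name $\pi$. The image under $\pi$ of the space of $SL_2$-invariant admissible elements of degree $6$ contains $\tau\otimes\sigma$. Lift this subspace $W$-equivariantly. We obtain $SL_2$-invariant admissible elements $m_1,m_2,m_3$ of degree $6$ with
$$\pi(m_k)=a_k\otimes\sigma,\qquad m_1+m_2+m_3=0,\qquad s_\alpha m_k=-m_k\quad(\alpha\in\Phi_k).$$

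\emph{Step 2.} Call \emph{plane} the span in $\ft$ of a root subsystem of type $A_2$. A plane contains exactly one root of each $\Phi_k$, and two positive roots from different sets lie in exactly one plane. All planes are $W$-conjugate. On the plane $\Pi=\{x_1+x_2+x_3=x_4=0\}$, the restriction of $\sigma$ to $\Pi\times\Pi$ is $\pm\prod_{i<j\le3}(x_i\xi_j-x_j\xi_i)$. So $\sigma$ is nonzero on $\Pi\times\Pi$ for every plane $\Pi$.

Fix $k$ and write $\Phi_k=\{\alpha_1,\dots,\alpha_4\}$. Use the coordinates $p_i=(\alpha_i(x),\alpha_i(\xi))$ and the brackets $[ij]=\det(p_i,p_j)$. Consider the part of $m_k$ of degree $d_i$ in $p_i$. Its component in $V^T_{\alpha_i,j}$ vanishes unless $j\le d_i$, by admissibility. It also vanishes unless $j+d_i$ is odd, because $s_{\alpha_i}m_k=-m_k$. So only degrees $d_i\ge1$ occur, and for $d_i=1$ the coefficients are fixed by $SL_2^{\alpha_i}$.

Let $\Pi$ be a plane containing $\alpha_1$. It is spanned by $\alpha_1$ and a vector $\alpha_2\pm\alpha_3\pm\alpha_4$, so the brackets $[ij]$ with $i,j\ge2$ vanish on $\Pi\times\Pi$. Now $m_k$ is a cubic polynomial in the brackets. So only its part of multidegree $(3,1,1,1)$ survives on $\Pi\times\Pi$. This part is $v\otimes[12][13][14]$, where $v$ is fixed by $SL_2^{\alpha_j}$ for $j=2,3,4$.

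On $\Pi\times\Pi$ the polynomial $[12][13][14]$ is a multiple of $\sigma$, as both are $SL_2$-invariant of degree $6$. The ratio is the same for the four planes through $\alpha_1$. Indeed, the reflections $s_{\alpha_2},s_{\alpha_3},s_{\alpha_4}$ permute these planes transitively and change the sign of both polynomials.

To sum up, for each $\alpha\in\Phi_k$ there is a vector $v_\alpha\in V^T$, fixed by $SL_2^\beta$ for all $\beta\in\Phi_k\setminus\{\alpha\}$, such that $m_k=v_\alpha\otimes\sigma$ on $\Pi\times\Pi$ for every plane $\Pi\ni\alpha$.

\smallskip
\emph{Step 3.} If $\alpha,\beta,\gamma$ are the positive roots in a plane, then $v_\alpha+v_\beta+v_\gamma=0$. Summing over the four planes through $\alpha\in\Phi_k$ gives $4v_\alpha=-\sum_{\beta\notin\Phi_k}v_\beta$. So $u_k=v_\alpha$ depends only on $k$. Therefore $u_k$ is fixed by $SL_2^\alpha$ for all $\alpha\in\Phi_k$, and
$$u_1+u_2+u_3=0,\qquad\pi(u_2)=a_2\ne0.$$
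Projecting to a suitable simple summand, we may assume that $V$ is simple and $\pi(u_2)\neq0$. In particular $\tau$ occurs in $V^T$.

Set $u=X_\theta u_2=-X_\theta u_3$. If $u=0$, then $u_2$ is fixed by $SL_2^\theta$ and by the $SL_2^\beta$ with $\beta\in\Phi_2$. These generate $G$, so $V$ is trivial, which is absurd.

So $u\neq0$. A root $\beta$ with $\langle\beta,\theta^\vee\rangle=1$ lies in $\Phi_2$ or $\Phi_3$, and $X_\beta$ commutes with $X_\theta$. Hence $X_\beta u=0$. These $X_\beta$ generate the nilradical of the parabolic subalgebra defined by $\theta^\vee$. Since $u$ has weight $\theta$, the highest weight $\lambda$ of $V$ satisfies $\langle\lambda,\theta^\vee\rangle=2$. As $\lambda\in Q$, the module $V$ is the adjoint module or one of the three modules of dimension $35$ with highest weights $2\varpi_1,2\varpi_3,2\varpi_4$. Their zero weight spaces are simple $W$-modules of dimensions $4$ and $3$. So they do not contain $\tau$, a contradiction.
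\end{proof}

\subsubsection{Failure of the conjecture}

\begin{theorem}\label{thm:B}
If $G$ is not of type $A$, then $\ba$ is not surjective, and it is not injective on $H^\bullet(Y^0)^{\ell\Lambda}$.
\end{theorem}

\begin{proof}
The modules $\chi(N^0)$ and $\ch_\bullet(\sN)$ are the quotients of $N^0$ and $\sN$ by their torsion, and this remains true after completion at $\fm$. By Corollary \ref{cor:flat}(b) and Proposition \ref{prop:compare}, it is enough to show that $\ch_\bullet(\sN)_\fm$ is not flat over $R$. Suppose that it is flat.

The group $G$ has a standard Levi subgroup whose derived group $G'$ is of type $B_2$, $G_2$ or $D_4$. We mark the objects attached to $G'$ with a prime. Extend the polynomial $\sigma$ of $G'$ to $\ft\times\ft$ by the orthogonal projection $\ft\to\ft'$. Set
$$n(x,t)=\sigma(x,y(t))\prod_\alpha\alpha(x),$$
where the product is over the positive roots which are not roots of $G'$. Then $n\in\bigcap_\alpha I_\alpha$.

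By Lemma \ref{lem:cov}(c) and flatness, the function supported at $1\in W$ with value $n$ lies in $\ch_\bullet(\sN)_\fm$. The map $\cR^T\to\sN$ is surjective. So there are $f\in\sP$ with $f(0,1)=1$ and a $T$-invariant function $F\in\C[X]$ such that, on $\ft\times T$,
$$F(\fb,x,t)=f(x,t)\,n(x,t),\qquad F(w\fb,x,t)=0\quad(w\ne1).$$

Let $\mathfrak z$ be the center of the Levi subalgebra, and $\mathfrak v$ the nilradical of its standard parabolic subalgebra. Choose a generic point $x_0\in\mathfrak z$. Pull $F$ back along the $G'$-equivariant map
$$X'\to X,\qquad(\fb'',x,g)\mapsto(\fb''+\mathfrak z+\mathfrak v,\ x_0+x,\ g).$$
After rescaling we get a $T'$-invariant function $F'$ on $X'$. It vanishes on $\{w\fb'\}\times\ft'\times T'$ for $w\in W'\setminus\{1\}$, and
$$F'(\fb',x,\exp\xi)=\sigma(x,\xi)+\text{terms of higher degree}.$$

Let $V$ be the dual of the $G'$-module generated by $F'$. Evaluation is an equivariant map $m:X'\to V$, and $F'=\langle\phi,m\rangle$ with $\phi\in(V^*)^{T'}$. By equivariance,
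$$\langle\phi,w\,m(\fb',x,t)\rangle=F'(w\fb',wx,wt)\qquad(w\in W').$$
Define $\pi:V^{T'}\to\C[W']$ by $\pi(v)=\sum_w\langle\phi,w^{-1}v\rangle\,w$. It is $W'$-linear, and it sends the component of degree $\deg\sigma$ of $m(\fb',x,\exp\xi)$ to $1\otimes\sigma$. This component is admissible by Lemma \ref{lem:adm}. This contradicts Proposition \ref{prop:obstr}.
\end{proof}

\appendix
\section{Natural transformations and $\mathfrak{sl}_2$-categorifications}

Let $\cV=\bigoplus_j\cV_j$ be an $\mathfrak{sl}_2$-categorification with finitely many weights $j$. We use the following facts from \cite[\S5]{CR}. The functors $E,F$ are exact and biadjoint, and so are their divided powers $E^{(m)},F^{(m)}$. On $\cV_j$ with $j\ge0$ there is an isomorphism $EF\simeq FE\oplus\id^{\oplus j}$, and symmetrically for $j\le0$.

Let $\Sigma$ be an autoequivalence which commutes with all the structure. Let $Z_j$ be the space of natural transformations $\id\to\Sigma$ on $\cV_j$. As before, a simple object is \emph{marked} if it is a composition factor of the image of $z_M$, for some $z\in Z_j$ and some $M\in\cV_j$.

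\begin{lemma}\label{lem:sl2}
Let $m\ge0$, and assume that $Z_j=0$ for $|j|>m$. If $L\in\cV_m$ is marked, then $EL=0$, and $F^{(m)}L$ is simple and marked. The same holds for $L\in\cV_{-m}$, with $E$ and $F$ exchanged.
\end{lemma}

\begin{proof}
Let $H_j$ be the space of natural transformations $E\to\Sigma E$ on $\cV_j$. For $j\ge m$, biadjointness and the isomorphism above give
$$H_j\simeq\Hom(EF|_{\cV_{j+2}},\Sigma)\simeq\Hom(FE|_{\cV_{j+2}},\Sigma)\oplus Z_{j+2}^{\oplus(j+2)}\simeq H_{j+2}.$$
Since $H_j=0$ for large $j$, we get $H_m=0$. So $E(z_M)=0$ for all $z\in Z_m$ and $M\in\cV_m$. In other words, the image of $z_M$ lies in the Serre subcategory $\cD=\ker E$ of $\cV_m$. In particular $EL=0$.

Let $\cD'=\ker F\subset\cV_{-m}$. The functors $F^{(m)}$ and $E^{(m)}$ exchange $\cD$ and $\cD'$, and they induce inverse maps on the Grothendieck groups. So the adjunction maps are invertible on the simple objects of $\cD$ and $\cD'$, and the two functors are inverse equivalences between $\cD$ and $\cD'$. Thus $F^{(m)}L$ is simple.

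For $M'\in\cV_{-m}$, let $q(M')$ and $s(M')$ be the largest quotient and the largest subobject of $M'$ in $\cD'$. By adjunction, $E^{(m)}q(M')$ and $E^{(m)}s(M')$ are the largest quotient and the largest subobject of $E^{(m)}M'$ in $\cD$. So $z_{E^{(m)}M'}$ factors through a morphism $E^{(m)}q(M')\to\Sigma E^{(m)}s(M')$. By the equivalence, it comes from a unique morphism $q(M')\to\Sigma s(M')$. This defines $z'\in Z_{-m}$ with $E^{(m)}(z'_{M'})=z_{E^{(m)}M'}$.

Finally, $F^{(m)}$ kills no simple object of $\cV_m$. So any $M\in\cV_m$ embeds in $E^{(m)}M'$ with $M'=F^{(m)}M$, and the image of $z_M$ embeds in $E^{(m)}(\operatorname{im}z'_{M'})$. If $L$ is a composition factor of the former, then $F^{(m)}L$ is a composition factor of $\operatorname{im}z'_{M'}$. The case of $\cV_{-m}$ is symmetric.
\end{proof}

\end{document}
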